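\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,fullpage}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BG}{\mathbb G}
\newcommand{\BA}{\mathbb A}
\newcommand{\BD}{\mathbb D}
\newcommand{\BE}{\mathbb E}
\newcommand{\BM}{\mathbb M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CF}{\mathcal F}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sS}{\mathscr S}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\RM}{\mathrm M}
\newcommand{\naive}{\mathrm{naive}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rfl}{\mathrm{fl}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\wt}{\widetilde}
\newcommand{\pair}[1]{\langle #1\rangle}
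\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Moduli of abelian schemes for $2$-adic PEL Shimura varieties with parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Rapoport--Zink moduli description of PEL Shimura varieties to the prime $2$. The group may be of type A, C or D, with any signature and any ramification, and the level at $2$ is the stabilizer of any point of the Bruhat--Tits building. The new condition asks that the Poincar\'e bundle attached to certain homomorphisms $A\to A^\vee$ be trivial on the union of the two axes and the diagonal in $A\times A$. We show that such a homomorphism defines a quadratic form on de Rham homology, and we prove a Grothendieck--Messing theorem for this form. We deduce that the canonical integral model of Pappas--Rapoport is a union of connected components of a moduli space of abelian schemes, and that it has a local model diagram.
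\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime. In \cite{RZ}, Rapoport and Zink extend a Shimura variety of PEL type with parahoric level at $p$ to a moduli space of abelian schemes over the $p$-adic integers. Two facts control its geometry. The de Rham homology of the universal abelian scheme is locally isomorphic to a fixed polarized lattice chain, and deformations of the abelian scheme correspond to deformations of its Hodge filtration. Hence the moduli space is locally isomorphic to a closed subscheme of a product of Grassmannians. After passing to a flat closure, one obtains an integral model whose points are known over every base. Special cycles, for instance, are defined through this description.

The theory of polarized chains in \cite{RZ} assumes $p\neq 2$. In residue characteristic two, the parahoric group schemes of orthogonal and ramified unitary groups are described by quadratic forms \cite{BT87}, and these are not determined by their polar forms. Anschütz \cite{An} and Yang \cite{Y1} prove normal form theorems for some hermitian quadratic modules, and Yang uses them to construct the local models of wildly ramified unitary groups of odd dimension, signature $(n-1,1)$ and special level. However, polarizations and endomorphisms of an abelian scheme only give bilinear forms on its de Rham homology. To turn a local model into a moduli problem, one must produce the quadratic forms from the abelian scheme, over bases on which $2$ is a zero divisor.

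In this paper we do so, and we obtain a moduli description for every PEL Shimura datum at $p=2$. Our starting point is the following notion. Let $A$ be an abelian scheme over any scheme, with Poincar\'e bundle $\CP$. We call a homomorphism $f:A\to A^\vee$ \emph{even} if $(1\times f)^*\CP$, with its rigidification, is trivial on the scheme-theoretic union
\[
(A\times 0)\cup(0\times A)\cup\Delta_A\ \subset\ A\times A .
\]
In characteristic zero, this means that the pairing defined by $f$ on the $2$-adic Tate module is symmetric and even. Let $H(A)$ be the first de Rham homology of $A$.

\begin{thm}[Proposition \ref{prop-q}, Theorem \ref{thm-GM}]\label{intro-GM}
Let $f:A\to A^\vee$ be even.
\begin{enumerate}
\item The pairing defined by $f$ on $H(A)$ is the polar form of a canonical quadratic form $q_f$. This form commutes with base change and vanishes on the Hodge filtration.
\item Suppose that $A$ is defined over $R$, where $R'\to R$ is a small extension of artinian local rings with residue field $\overline{\mathbb F}_2$. Then $q_f$ lifts canonically to the value of the Dieudonn\'e crystal on $R'$. Given a lift $A'$ of $A$, the map $f$ lifts to an even homomorphism if and only if this form vanishes on the Hodge filtration of $A'$.
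\end{enumerate}
\end{thm}

From now on $p=2$. Set $k=\overline{\mathbb F}_2$, $W=W(k)$ and $\breve\BQ=W[1/2]$. Let $(B,*,V,\psi,h)$ be a rational PEL datum. Let $G'$ be its group of similitudes, $G$ the identity component of $G'$, and $(G,\mathsf X)$ the Shimura datum. We have $G=G'$ unless the PEL datum has a factor of type D. Let $E$ be the completion of the reflex field at a place above $2$. Fix a point $\mathbf x$ of the extended building of $G$ over $\BQ_2$. Let $\breve K\subset G(\breve\BQ)$ be its stabilizer, and let $\sG$ be the smooth affine model of $G$ over $\BZ_2$ with $\sG(W)=\breve K$. Its identity component $\sG^\circ$ is parahoric. We consider the Shimura variety $\Sh_K$ over $E$, where $K=\sG(\BZ_2)K^p$ and $K^p\subset G(\BA_f^p)$ is sufficiently small.

The Shimura datum does not change if we replace $V$ by $V^r$ and $B$ by $\End_G(V^r)$. So we always assume $B=\End_G(V)$. Let $\Lambda\subset V_{\BQ_2}$ be a $\sG$-stable lattice, and scale $\psi$ to be integral on it. Define
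\begin{itemize}
\item $\CO_B=\{b\in B\mid b\Lambda\subset\Lambda\}$;
\item $\CB$, the set of bilinear forms $\beta=\psi(-,b-)$ with $b\in B$ that are integral on $\Lambda$;
\item $\CQ$, the set of quadratic forms $q:\Lambda\to\BZ_2$ whose polar form $\beta_q$ lies in $\CB$.
\end{itemize}
Let $\sH$ be the group scheme of $\CO_B$-linear automorphisms of $\Lambda$ that multiply all these forms by a common unit. We call $\Lambda$ \emph{rigid} if this structure satisfies a normal form theorem, see Definition \ref{defn-rigid}. In that case $\sH$ is smooth.

Let $\CA^\naive$ be the functor that sends a locally noetherian $\CO_E$-scheme $S$ to the set of isomorphism classes of tuples $(A,\iota,\lambda,\eta)$ as follows.
\begin{enumerate}[label=\textbf{M\arabic*}]
\item $A$ is an abelian scheme over $S$ up to prime-to-$2$ isogeny, and $\iota$ is an action of $\CO_B$ satisfying the Kottwitz determinant condition. Further, $\lambda$ is a $\BZ_{(2)}$-polarization, taken up to positive elements of $\BZ_{(2)}^\times$. It induces $*$ on $B$, and the $2$-part of its degree is $[\Lambda^\vee:\Lambda]$. Finally, $\eta$ is a $K^p$-level structure.
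\item (Integrality condition) For $\beta=\psi(-,b-)\in\CB$, the map $\lambda_\beta=\lambda\circ\iota(b)$ lies in $\Hom(A,A^\vee)\otimes\BZ_{(2)}$.
\item (Evenness condition) For $q\in\CQ$, the map $\lambda_{\beta_q}$ is even.
\item (Type condition) At every geometric point $\Spec\kappa\to S$, the module $H(A)$, with its $\CO_B$-action and its bilinear and quadratic forms, is similar to $\Lambda\otimes\kappa$.
\end{enumerate}
The quadratic forms in \textbf{M4} are those of Theorem \ref{intro-GM}. If $\Lambda$ is rigid, the similitudes $\Lambda\otimes\CO_S\to H(A)$ form an $\sH$-torsor over $S$. The Hodge filtration maps this torsor to the \emph{naive local model} $\RM^\naive$. The latter classifies $\CO_B$-stable direct summands of $\Lambda\otimes\CO_S$ that satisfy the Kottwitz condition and on which all forms in $\CB$ and $\CQ$ vanish.

Let $\RM^\rfl\subset\RM^\naive$ be the closure of the generic fiber, and let $\RM^\loc$ be the normalization of $\RM^\rfl$. Let $\CA$ classify points of $\CA^\naive$ together with
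\begin{enumerate}[label=\textbf{M\arabic*},start=5]
\item an $\sH$-equivariant lift of the Hodge filtration from $\RM^\naive$ to $\RM^\loc$.
\end{enumerate}
Our main result is the following.

\begin{thm}\label{thm-main}
Let $(G,\mathsf X)$ be any Shimura datum of PEL type, and let $\mathbf x$ be any point of the building. After replacing $V$ by some $V^r$, there is a rigid lattice $\Lambda$ whose stabilizer in $G(\breve\BQ)$ is $\breve K$, and for which the following hold.
\begin{enumerate}
\item $\CA^\naive$ and $\CA$ are quasi-projective $\CO_E$-schemes. Their $\sH$-torsors are smooth of relative dimension $\dim G$ over $\RM^\naive$ and $\RM^\loc$ respectively. In particular, $\CA$ is flat and normal.
\item The canonical integral model $\sS_K$ of $\Sh_K$, in the sense of Pappas--Rapoport, is a union of connected components of $\CA$.
\item If the PEL datum has no factor of type D, then $\RM^\loc=\RM^\rfl$. So \textbf{M5} is a closed condition on the Hodge filtration.
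\end{enumerate}
Assertions (1) and (2) hold for every rigid lattice with stabilizer $\breve K$.
\end{thm}

Additional components occur in (2) for the same reason as for odd $p$: they already occur in the generic fiber. Let $\BM$ be the Scholze--Weinstein local model attached to $\sG^\circ$ and the Hodge cocharacter.

\begin{corollary}\label{cor-diagram}
There is a $\sG$-torsor over $\sS_K$ with a smooth equivariant morphism to $\BM$ of relative dimension $\dim G$. The scheme $\sS_K$ is Cohen--Macaulay with reduced special fiber, and so is the canonical model of level $\sG^\circ(\BZ_2)K^p$.
\end{corollary}

Evenness also makes sense for $2$-divisible groups. We obtain flat normal Rapoport--Zink spaces at $p=2$ in the same generality, see Theorem \ref{thm-RZ}.

We now describe the proofs. The form $q_f$ compares two trivializations of the Poincar\'e bundle on the second infinitesimal neighborhood of the origin in the universal vector extension. The main difficulty is to show that it is crystalline. We prove this when $f$ is an isomorphism, by showing that its even deformations are unobstructed, so that one may divide by $2$ in the universal case. The general case follows by a stabilization argument. The normal form theorem needs no classification of lattices. We show that $\Lambda$ is rigid as soon as it has the order spanned by $\breve K$ as a direct summand. Finally, we must know that the open condition \textbf{M4} loses no point of the canonical model. This follows from the extension theorem for parahoric torsors in \cite{An}.

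Let us compare with earlier work at $p=2$. Moduli descriptions are known for types A and C at hyperspecial level \cite{Ko}, and for unramified unitary groups at parahoric level \cite[Appendix A]{RSZ}. Kirch \cite{Ki} constructs a Rapoport--Zink space for ramified $\mathrm{GU}(1,1)$ by means of a straightening condition. Vasiu \cite{Va} obtains smooth models of type D at hyperspecial level by normalization, and Kim--Madapusi Pera \cite{KM} treat abelian type at that level. The canonical models $\sS_K$ exist by \cite{PR24,DHKZ}, again as normalizations. Local model diagrams are constructed in \cite{KP,KPZ} for odd $p$. Yang \cite{Y2} constructs them for $p=2$ in two cases. The first is that of unramified groups without factors of type $D^{\mathbb H}$, at levels contained in a hyperspecial subgroup. The second is that of $\mathrm{GU}(n-1,1)$ over $\BQ$, with $n$ odd, at special level. We do not address the separate problem of finding explicit equations for $\RM^\rfl$. Any such equations, for example those in \cite{Y1}, make \textbf{M5} explicit.

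Some of our ingredients have older sources. The trivialization of the Poincar\'e bundle along the graph of $g-g^\vee$ is the Ribet section, see \cite{Br,BE}. The dimension count in \S\ref{sec-def} imitates Mumford's count for polarizations \cite{Oo}. The use of an auxiliary order to obtain smooth models of classical groups goes back to Gan--Yu \cite{GY}, and to Cho \cite{Cho} for $p=2$. The comparison with equal characteristic in \S\ref{sec-loc} follows the method of \cite{Go,PR08,AGLR}.

The paper is organized as follows. In \S\ref{sec-even} we define even homomorphisms and their quadratic forms, and in \S\ref{sec-def} we study their deformations. In \S\ref{sec-loc} we choose the lattice and prove Theorem \ref{thm-main} (3). We prove assertion (1) in \S\ref{sec-mod}, and assertion (2) in \S\ref{sec-comp}. Appendix \ref{app} contains the normal form theorem.

\section{Even homomorphisms}\label{sec-even}

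\subsection{Notations}
Unless stated otherwise, $X$ is either an abelian scheme over a scheme $S$, or a $2$-divisible group over a scheme $S$ on which $2$ is locally nilpotent. Let $I_X$ be the ideal of the zero section. Set $\Inf^rX=V(I_X^{r+1})$ and $\omega_X=I_X/I_X^2$. In both cases the completion of $X$ along the zero section is a formal Lie group \cite[II.3.3.18]{Me}. On a product of two formal Lie groups we have $I_1^a\cap I_2^b=I_1^aI_2^b$. So compatible trivializations of a line bundle on $V(I_1^a)$ and $V(I_2^b)$ glue to one on $V(I_1^aI_2^b)$.

For a $2$-divisible group $X$ over any base, let $\wt X$ be the sheaf of sequences $x=(x_0,x_1,\dots)$ in $X$ with $2x_{n+1}=x_n$. It is a sheaf of $\BQ_2$-vector spaces, and it contains $TX=\{x\mid x_0=0\}$. Write $\mu=\mu_{2^\infty}$. The Weil pairing extends to a $\BQ_2$-bilinear map $e:\wt X\times\wt{X^\vee}\to\wt\mu$, and we set $e_0(x,y)=e(x,y)_0$. A point $x$ of $TX$ is a homomorphism $X^\vee\to\mu$, and then $e_0(x,y)=x(y_0)$. Its differential is the Hodge--Tate map $\alpha:TX\to\omega_{X^\vee}$.

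The Poincar\'e biextension $\CP$ of $X\times X^\vee$ by $\BG_m$ is defined by descent as follows. It has bimultiplicative trivializations $s_1$ over $\wt X\times X^\vee$ and $s_2$ over $X\times\wt{X^\vee}$, related by
\begin{equation}\label{eq-s12}
s_1(x,y_0)=e_0(x,y)\,s_2(x_0,y).
\end{equation}
If $X=A[2^\infty]$, this is the restriction of the Poincar\'e biextension of $A$. Indeed, $s_1$ comes from $\CP(x_0,y_0)=\CP(x_n,2^ny_0)$ for large $n$, the section $s_2$ is defined in the same way, and \eqref{eq-s12} is the definition of the Weil pairing.

For both kinds of $X$, we write $\can$ for the canonical trivialization of $\CP$ on the union $V(I_XI_{X^\vee})$ of the axes. We identify $X^{\vee\vee}$ with $X$ so that the Poincar\'e biextension of $X^\vee$ is the transpose of $\CP^{-1}$. For $2$-divisible groups this is Cartier biduality. For abelian schemes it is minus the usual identification. For $g:X\to X^\vee$, we denote the dual homomorphism by $g^t:X\to X^\vee$. Thus
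\begin{equation}\label{eq-transpose}
\CP(x,g^ty)=\CP(y,gx)^{-1}.
\end{equation}
We call $g$ \emph{symmetric} if $g^t=g$. This means that its Weil pairing is symmetric; a polarization satisfies $\lambda^t=-\lambda$. For $f:X\to X^\vee$ and $g:X_1\to X$, we set $g^*f=g^\vee fg$.

For a $2$-divisible group $X$, set
\[
Y_X=\{x\in\wt X\mid x_0\in\Inf^1X\}.
\]
This is an inverse limit of finite locally free $S$-schemes along faithfully flat maps. It is a square-zero thickening of $TX$ with ideal $\omega_X\otimes\CO_{TX}$. When $J$ is a square-zero ideal, we identify the points of $X$ that vanish modulo $J$ with $J\otimes\Lie X$.

\begin{lemma}\label{lem-legendre}
Let $R$ be a ring over $S$ with a square-zero ideal $J$. Let $x\in\wt X(R)$ and $y\in\wt{X^\vee}(R)$ be such that $x_0$ and $y_0$ vanish modulo $J$. Then
\[
s_1(x,y_0)=(1+\pair{\alpha(x),y_0})\,\can,\qquad e_0(x,y)=1+\pair{\alpha(x),y_0}+\pair{\alpha(y),x_0}.
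\]
\end{lemma}
\begin{proof}
The point $(x,y_0)$ lies in the union of the closed subschemes $TX\times\Inf^1X^\vee$ and $Y_X\times 0$ of $Y_X\times\Inf^1X^\vee$. On the first, $s_2=\can$ and $e_0(x,y)=x(y_0)$. On the second, $s_1=\can$. This proves the first formula. In the same way $s_2=(1-\pair{\alpha(y),x_0})\can$, and the second formula follows from \eqref{eq-s12}.
\end{proof}

\subsection{Definition and first properties}
For $f:X\to X^\vee$, set $L_f=(1,f)^*\CP$. The map $(1,f)$ sends $\Inf^1X$ into the union of the axes. So $L_f$ has a trivialization $\can$ on $\Inf^1X$.

If $X$ is a $2$-divisible group over any base and $f$ is symmetric, we define for $x\in\wt X$
\[
Q_f(x)=e_0(x/2,fx),\qquad \tau_f(x)=Q_f(x)^{-1}s_1(x,fx_0)\in L_f(x_0).
\]
For $w\in TX$ we have $\tau_f(x+w)=Q_f(w)^{-1}\tau_f(x)$. So $\tau_f$ descends to $X$ if and only if $Q_f=1$ on $TX$. The restriction of $Q_f$ to $TX$ comes from the character of $X[2]$ that sends $w_1$ to the Weil pairing of $w_1$ and $fw_1$.

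\begin{defn}\label{defn-even}
\begin{enumerate}
\item Let $X$ be an abelian scheme. We call $f$ \emph{even} if $L_f$ has a trivialization $\tau_f$ that equals $\can$ on $\Inf^1X$. Such a trivialization is unique.
\item Let $X$ be a $2$-divisible group. We call $f$ \emph{even} if it is symmetric and
\begin{equation}\label{eq-even}
Q_f(x)=1+\pair{\alpha(x),fx_0}\quad\text{on }Y_X.
\end{equation}
By Lemma \ref{lem-legendre}, this says that $\tau_f$ descends to $X$ and equals $\can$ on $\Inf^1X$.
\end{enumerate}
\end{defn}

The diagonal of $X\times X$ meets the union of the axes in $\Inf^1X$. So (1) agrees with the definition in the introduction.

\begin{lemma}\label{lem-basic}
\begin{enumerate}
\item Even homomorphisms are symmetric. They form a group, which contains all $g+g^t$, and they are stable under $f\mapsto g^*f$.
\item Evenness is a closed condition on $S$.
\item Let $A$ be an abelian scheme and $f:A\to A^\vee$ be symmetric. If $2$ is locally nilpotent on $S$, then $f$ is even if and only if $f[2^\infty]$ is even. If $2$ is invertible on $S$, then $f$ is even if and only if its pairing on $T_2A$ is even.
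\item Let $R$ be a complete noetherian local domain of mixed characteristic $(0,2)$. Let $X$ be a $2$-divisible group over $R$, and let $f$ be symmetric. If the pairing on the Tate module is even at one point of $\Spec R[1/2]$, then $f$ is even modulo every power of $\fm_R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On an abelian scheme, the homomorphism $X\to X^\vee$ attached to the line bundle $L_f$ is $f-f^t$. So it vanishes if $L_f$ is trivial. For the other assertions, we take $\tau_{f+f'}=\tau_f\tau_{f'}$ and $\tau_{g^*f}=g^*\tau_f$. For $\tau_{g+g^t}$ we take the tautological trivialization of $L_g\otimes L_g^{-1}$ given by \eqref{eq-transpose}. For $2$-divisible groups, these identities follow from the formula for $\tau_f$ and from \eqref{eq-s12}.

(2) For an abelian scheme we impose, in this order, the vanishing of $f-f^t$, of the section $L_f$ of $X^\vee$, and of the section $\tau_f/\can-1$ of $\omega_X$. For a $2$-divisible group, symmetry is closed by \cite[Proposition 2.9]{RZ} or directly, and \eqref{eq-even} is the vanishing of a function on a finite locally free $S$-scheme.

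(3) Let $X=A[2^\infty]$, over any base. By \eqref{eq-transpose}, the bundle $L_f^2$ on $A$ has a trivialization $\sigma$, equal to $\can^2$ on $\Inf^1A$. On $\wt X$ we have $\sigma=s_1s_2=\tau_f^2$. Hence, under $[2]^*L_f=L_f^4$,
\[
\tau_f(2x)=\sigma(x_0)^2 .
\]
The bundle $L_f$ is trivial if and only if $\sigma^2$ is invariant under $A[2]$. This can be tested on $X$, since functions on $A$ are constant. So $L_f$ is trivial if and only if $\tau_f$ descends to $X$. In that case the trivialization $\tau$ of $L_f$ normalized at $0$ restricts to $\tau_f$. If $2$ is locally nilpotent, we conclude because $\Inf^1X=\Inf^1A$. If $2$ is invertible, then $\tau^2=\sigma$ forces $\tau=\can$ on $\Inf^1A$.

(4) The character $Q_f|_{TX}$ is a section of $X^\vee[2]$. It vanishes at one point of the connected scheme $\Spec R[1/2]$, and hence on $\Spec R$. So the difference of the two sides of \eqref{eq-even} lies in $\omega_X\otimes\CO_{TX}$ modulo each power of $\fm_R$. It is killed by $2$, by Lemma \ref{lem-legendre} with $y=fx$. The $\fm_R$-adic completion of the flat module $\omega_X\otimes\CO_{TX}$ has no $2$-torsion. So the difference is zero.
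\end{proof}

By (1), evenness is unchanged when we multiply $f$ by an odd integer. So it makes sense for elements of $\Hom(A,A^\vee)\otimes\BZ_{(2)}$.

\subsection{The quadratic form}
Let $\BE(X)$ be the universal vector extension of $X$. A point $z$ of $\BE(X)$ is a point $\bar z$ of $X$, together with a trivialization of $\CP$ on $\bar z\times\Inf^1X^\vee$ that extends $\can$ at $(\bar z,0)$, see \cite[I.2.6]{MM}. We embed $\omega_{X^\vee}$ by $w\mapsto(0,(1+w)\can)$. For a $2$-divisible group, $s_1$ identifies $\BE(X)$ with the pushout of $TX\to\wt X\to X$ along $\alpha$. We set $H(X)=\Lie\BE(X)$. The Hodge filtration is $\CF=\omega_{X^\vee}\subset H(X)$.

On $\BE(X)\times X^\vee$, the tautological trivialization of $\CP$ over $\BE(X)\times\Inf^1X^\vee$ glues with $\can$ over $0\times X^\vee$. This gives a trivialization
\[
r_X\quad\text{of }\CP\text{ on }V(I_{\BE(X)}I_{X^\vee}^2).
\]
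Similarly $r_{X^\vee}$ trivializes $\CP^{-1}$. The product $r_Xr_{X^\vee}$ is a function on $V(I_1I_2^2+I_1^2I_2)\subset\BE(X)\times\BE(X^\vee)$ that equals $1$ on the axes. So it is $1+\Phi$ for a bilinear pairing
\[
\Phi:H(X)\times H(X^\vee)\to\CO_S .
\]
Up to sign, this is Deligne's pairing \cite[10.2.7]{De}. By construction it is functorial, and it is symmetric under biduality. For $w\in\CF$ we have $\Phi(w,z')=\pair{w,\bar z'}$. In particular $\Phi$ is perfect.

Now let $f$ be even. The map $z\mapsto(z,f\bar z)$ sends $\Inf^2\BE(X)$ into the domain of $r_X$. On $\Inf^1\BE(X)$, both $r_X(z,f\bar z)$ and $\tau_f(\bar z)$ equal $\can$. So we may define
\[
\frac{r_X(z,f\bar z)}{\tau_f(\bar z)}=1+q_f(z),\qquad q_f\in I_{\BE(X)}^2/I_{\BE(X)}^3=\mathrm{Sym}^2(H(X)^\vee).
\]

\begin{prop}\label{prop-q}
The quadratic form $q_f$ commutes with base change and vanishes on $\CF$. We have
\begin{equation}\label{eq-rules}
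q_{f+f'}=q_f+q_{f'},\qquad q_{g^*f}=q_f\circ g,\qquad q_{g+g^t}(z)=\Phi(z,gz).
\end{equation}
The polar form of $q_f$ is $\Phi(z,fz')$.
\end{prop}
\begin{proof}
The construction commutes with base change. On the subgroup $\omega_{X^\vee}$ we have $\bar z=0$, so both trivializations equal $\can$ there.

For the first rule we need $r_X(z,y+y')=r_X(z,y)r_X(z,y')$ modulo $I_{\BE(X)}I_{X^\vee\times X^\vee}^2$. This holds for $z=0$, for $y=0$ and for $y'=0$, which is enough. The second rule is the functoriality of $r_X$ and $\tau_f$. For the third, \eqref{eq-transpose} identifies $r_X(z,g^t\bar z)$ with $r_{X^\vee}(gz,\bar z)$.

Finally, let $m,p_1,p_2:X\times X\to X$ be the sum and the projections. Then $m^*f-p_1^*f-p_2^*f=g+g^t$ for $g=p_1^\vee fp_2$. So the formula for the polar form follows from \eqref{eq-rules}.
\end{proof}

By the proof of Lemma \ref{lem-basic} (3), the constructions for $A$ and for $A[2^\infty]$ agree when $2$ is locally nilpotent.

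\begin{example}
The condition on $\Inf^1X$ in Definition \ref{defn-even} cannot be omitted. Let $A$ be the supersingular elliptic curve over $k$, with principal polarization $\lambda$. Let $\Pi$ be an endomorphism with $\Pi^2=-2$. Then $f=\lambda\Pi$ is symmetric, and $L_f$ is trivial because $A[2](k)=0$. But $\Pi$ is a nonzero nilpotent operator on the symplectic plane $H(A)$. So $\Phi(z,fz)$ is not identically zero, and $\Phi(z,fz')$ is not the polar form of any quadratic form.
\end{example}

\section{Deformations of even homomorphisms}\label{sec-def}

In this section $X$ is a $2$-divisible group. Artinian rings are local $W$-algebras with residue field $k$. A square-zero ideal always carries the trivial divided powers.

\subsection{Periods}\label{subsec-periods}
Let $\BD(X)$ be the covariant Dieudonn\'e crystal \cite{Me,MM,BBM}. Suppose that $R'\to R$ has square-zero kernel, and that $X'$ lifts $X$ to $R'$. Then $\BD(X)(R')=H(X')$. By the Grothendieck--Messing theorem \cite[V.1.6]{Me}, lifts of $X$ correspond to lifts of the Hodge filtration, and a homomorphism lifts if and only if it respects the lifted filtrations.

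The crystals of $\BQ_2/\BZ_2$ and of $\mu$ are trivialized by $dT/T$ and by its dual. There is a functorial perfect pairing $\pair{-,-}$ between $\BD(X)$ and $\BD(X^\vee)$, which we normalize so that these two generators are dual.

Let $J\subset R$ be a divided power ideal. A point $x\in TX(R/J)$ is a homomorphism $\BQ_2/\BZ_2\to X$ over $R/J$. Its \emph{period} is $\rho(x)=\BD(x)(1)\in\BD(X)(R)$. By functoriality,
\begin{equation}\label{eq-period}
\pair{\rho(x),\rho(y)}=\rho(e(x,y)).
\end{equation}
Suppose that $J^2=0$ and that $X$ is defined over $R$. Then $x$ lifts uniquely to $\wt X(R)$, and
\begin{equation}\label{eq-rho}
\rho(x)=y+z,\quad\text{where $y\in\CF$ lifts $\alpha(x)$ and $z\in J\cdot H(X)$ lifts $x_0\in J\otimes\Lie X$.}
\end{equation}
Indeed, by \cite[IV.2.2]{Me}, the map $\BD(x)$ is the differential of a homomorphism $\BE(\BQ_2/\BZ_2)\to\BE(X)$ that sends $1\in\BG_a$ to $y+\exp(z)$. The group $\BE(\BQ_2/\BZ_2)$ is the pushout of $\BQ_2\leftarrow\BZ_2\to\BG_a$. The induced map $\BQ_2\to X$ is the unique lift of $x$, so it sends $1$ to $x_0$.

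We will use the following consequence:
\begin{equation}\label{eq-span}
\text{a linear form on $H(X)$ that kills the period of the universal point of $Y_X$ is zero.}
\end{equation}
Such a form vanishes on $\CF$, because $\Lie X^\vee\to\Hom(TX,\BG_a)$ is injective. It then vanishes on $\Lie X$, because $Y_X\to\Inf^1X$ is faithfully flat.

\begin{lemma}\label{lem-pairings}
Over an artinian ring, $\Phi$ equals the crystalline pairing.
\end{lemma}
\begin{proof}
Apply \eqref{eq-period}, \eqref{eq-rho} and Lemma \ref{lem-legendre} to the universal point of $TX\times Y_{X^\vee}$. With \eqref{eq-span}, this shows that the two pairings agree on $\omega_{X^\vee}\times H(X^\vee)$. They agree on $H(X)\times\omega_X$ for the same reason. So over any base their difference is a functorial pairing of $\Lie X$ with $\Lie X^\vee$.

It vanishes if the connected part $X^0$ is multiplicative, because then $\Lie X=\Lie X^0$ and $(X^0)^\vee$ is \'etale. The universal deformation of a $2$-divisible group over $k$ is generically ordinary in characteristic $2$. The ring $(W/2^n)[[t_1,\dots,t_r]]$ injects into its localization at $(2)$. So the difference vanishes in the universal case.
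\end{proof}

\begin{lemma}\label{lem-square}
Let $X$ be defined over $k$. Let $x$ be the universal point of $Y_X$, and write $\rho(x)=y+z$ as in \eqref{eq-rho}. If $\xi$ is a linear form on $\CF$ with $\xi(y)^2=0$, then $\xi=0$.
\end{lemma}
\begin{proof}
The Frobenius $X\to X^{(2)}$ induces a linear map $\phi:H(X)\to H(X)^{(2)}$ with image $\CF^{(2)}$. It sends $x$ to its Frobenius pullback. Hence $\phi(\rho(x))=\rho(x)^{(2)}=y^{(2)}$. So the linear form $\xi^{(2)}\circ\phi$ takes the value $\xi(y)^2=0$ on $\rho(x)$. By \eqref{eq-span} it is zero, and so $\xi=0$.
\end{proof}

\subsection{Breuil--Kisin modules}\label{subsec-BK}
Let $L/\breve\BQ$ be finite. Write $\CO_L=\fS/(\mathcal E)$, where $\fS=W[[u]]$ and $\mathcal E$ is an Eisenstein polynomial with $\mathcal E(0)=2$. We need the following results of Kisin, Kim and Lau; see \cite[Theorem 2.12]{KM} and the discussion preceding it.
\begin{itemize}
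\item There is a fully faithful tensor functor $\fM$ from lattices in crystalline representations to Breuil--Kisin modules over $\fS$. After a faithfully flat extension of $\fS_{(2)}$, it becomes isomorphic to the forgetful tensor functor.
\item The functor $X\mapsto\fM((T_2X)^\vee)$ is an anti-equivalence from $2$-divisible groups over $\CO_L$ to modules of height at most one.
\item The crystalline comparison identifies the reductions of $\varphi^*\fM(T_2X)$ modulo $u$ and modulo $\mathcal E$ with $\BD(X_k)(W)$ and $H(X)$.
\end{itemize}
The comparison is given by periods. So it respects the duality pairings, by \eqref{eq-period}.

\subsection{Even isomorphisms}
\begin{prop}\label{prop-smooth}
Let $X$ be of dimension $d$ over $k$, and let $f:X\to X^\vee$ be an even isomorphism. The deformations of $X$ to which $f$ lifts as an even homomorphism are pro-represented by a power series ring $R^{\mathrm{ev}}$ over $W$ in $d(d-1)/2$ variables. Their tangent space is
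\[
\mathfrak t=\{\delta\in\Hom(\CF,H(X)/\CF)\mid \Phi(y,f\delta y)=0\text{ for all }y\in\CF\}.
\]
\end{prop}
\begin{proof}
By Lemma \ref{lem-basic} (2), the functor is pro-represented by a quotient $R^{\mathrm{ev}}$ of the universal deformation ring $R^{\mathrm{u}}$ of $X$. The latter is a power series ring in $d^2$ variables. The space $\mathfrak t$ has dimension $d(d-1)/2$.

Let $N=\BD(X)(W)$, with the perfect symmetric form $b(z,z')=\pair{z,fz'}$. By Proposition \ref{prop-q} and Lemma \ref{lem-pairings}, $b(z,z)$ is divisible by $2$. So $q(z)=b(z,z)/2$ is a quadratic form on $N$. The preimage of $\CF$ in $N$ is the image of the Verschiebung, which multiplies $q$ by $2$ up to a Frobenius twist. So $q$ vanishes on $\CF$.

\emph{Step 1: the tangent space is contained in $\mathfrak t$.} Let $C=\CO(TX)$, with universal point $x$. Since $Q_f=1$ on $TX$, the element $x^\natural=e(x/2,fx)$ lies in $T\mu(C)$. The ring $C$ is the quotient of a perfect ring by a regular sequence \cite[\S3.3]{SW13}. So $A_{\mathrm{cris}}(C)$ has no $2$-torsion \cite[Theorem 8.14]{BMS}. Dividing \eqref{eq-period} by $2$ in this ring gives
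\begin{equation}\label{eq-half}
\rho(x^\natural)=q(\rho(x)).
\end{equation}
By the universal property of $A_{\mathrm{cris}}(C)$, this holds in every $k$-algebra that is a divided power thickening of $C$.

Let $(X',f')$ be an even deformation over $k[\varepsilon]$. Its Hodge filtration $\CF'\subset N\otimes k[\varepsilon]$ is the graph of $\varepsilon\delta$ for some $\delta\in\Hom(\CF,H(X)/\CF)$. The form $b$ vanishes on $\CF'$. So the restriction of $q$ to $\CF'$ is additive, and it is given by
\[
\varepsilon\, b(y,\delta y)=\varepsilon\,\xi(y)^2
\]
for a linear form $\xi$ on $\CF$. We must show that $\xi=0$.

Let $R=\CO(Y_{X'})$, and let $J$ be the ideal of $TX'$. The trivial divided powers on $J$ and on $\varepsilon R$ extend to $J+\varepsilon R$, by \cite[3.12]{BO}. This makes $R$ a divided power thickening of $C$. So \eqref{eq-half} holds in $R$ for the universal point $x$ of $Y_{X'}$. By the crystal property, we may compute both periods with respect to $J$. Write $\rho(x)=y+z$ as in \eqref{eq-rho}, with $y\in\CF'\otimes R$. Since $J^2=0$,
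\[
q(\rho(x))=q(y)+b(y,z).
\]
On the other hand, \eqref{eq-rho} for $\mu$ and the evenness of $f'$ give
\[
\rho(x^\natural)=Q_{f'}(x)-1=\pair{\alpha(x),f'x_0}=b(y,z).
\]
Hence $\varepsilon\xi(y)^2=q(y)=0$. As $R$ is flat over $k[\varepsilon]$, we get $\xi(y)^2=0$ in $R/\varepsilon=\CO(Y_X)$. So $\xi=0$ by Lemma \ref{lem-square}.

\emph{Step 2: there is a lift to $W$ with even Tate module.} Let $D$ be the pullback of the contravariant Dieudonn\'e module of $X$ by the inverse of the Frobenius $\sigma$ of $W$. It has a quadratic form $q$ with perfect polar form, and $q(\varphi z)=2\sigma(q(z))$. So the kernel of $\varphi$ on $D/2D$ is totally isotropic of dimension $d$. Choose a decomposition $D=D_1\oplus D_0$ into totally isotropic summands such that $D_1$ lifts this kernel.

On $\fM=D\otimes\fS$, define a semilinear operator as $(\mathcal E/2)\varphi$ on $D_1$ and $\varphi$ on $D_0$, where $\mathcal E=u+2$. This is a Breuil--Kisin module of height one, whose Frobenius multiplies $q$ by $\mathcal E$. By \S\ref{subsec-BK} and Tate's theorem, it defines a lift of $(X,f)$ to $W$. The pairing on the Tate module is even, since it becomes even over a faithfully flat extension of $\fS_{(2)}$.

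\emph{Step 3.} Let $\mathfrak a\subset R^{\mathrm u}$ be the ideal of the locus where $f$ lifts. Apply the Grothendieck--Messing theorem to $R^{\mathrm u}/\fm\mathfrak a\to R^{\mathrm u}/\mathfrak a$. It shows that $\mathfrak a/\fm\mathfrak a$ is generated by the entries of the symmetric form $b$ on the Hodge filtration. So $\mathfrak a$ has at most $d(d+1)/2$ generators. Hence each irreducible component of $\Spec R^{\mathrm u}/\mathfrak a$ has dimension at least $1+d(d-1)/2$.

Take a reduced irreducible component through the point of Step 2. It lies in $\Spec R^{\mathrm{ev}}$, by Lemma \ref{lem-basic} (4). By Step 1, $R^{\mathrm{ev}}$ is a quotient of a power series ring over $W$ in $d(d-1)/2$ variables. For dimension reasons it equals this ring, and its tangent space is all of $\mathfrak t$.
\end{proof}

\subsection{The general case}
A \emph{small extension} is a surjection $R'\to R$ of artinian rings whose kernel $J$ is killed by $\fm_{R'}$.

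\begin{thm}\label{thm-GM}
Let $R'\to R$ be a small extension. To each $2$-divisible group $X$ over $R$ and each even $f:X\to X^\vee$ one can attach a quadratic form $q'_f$ on $\BD(X)(R')$, lifting $q_f$, with the following properties.
\begin{enumerate}
\item The rules \eqref{eq-rules} hold for $q'$, with the crystalline pairing in place of $\Phi$.
\item Let $X'$ be a lift of $X$ with Hodge filtration $\CF'$. Then $f$ lifts to an even homomorphism $f':X'\to X'^\vee$ if and only if $q'_f$ vanishes on $\CF'$. In that case $q'_f=q_{f'}$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose first that $f$ is an isomorphism. By Proposition \ref{prop-smooth} there is an even lift $(X',f')$. We set $q'_f=q_{f'}$. Any two even lifts are induced from the two universal ones over the first infinitesimal neighborhood of the diagonal in $R^{\mathrm{ev}}\widehat\otimes_WR^{\mathrm{ev}}$. This ring has no $2$-torsion. The crystal isomorphism preserves the polar forms, and so it preserves the quadratic forms there. Thus $q'_f$ does not depend on the lift. It follows that $q'_f$ is compatible with isomorphisms and with orthogonal sums.

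Taking the Hodge filtration maps the even lifts to the $q'_f$-isotropic lifts of $\CF$. This is an equivariant map of torsors under $J\otimes\mathfrak t$, by Proposition \ref{prop-smooth}. So it is bijective, and (2) holds for isomorphisms.

Now let $f$ be arbitrary. On $\widehat X=X\times X^\vee$, consider
\[
\widehat f=p_1^*f+p_1^\vee p_2+(p_1^\vee p_2)^t .
\]
It is an even isomorphism, and $q_{\widehat f}(z,z')=q_f(z)+\Phi(z,z')$. We define $q'_f$ as the restriction of $q'_{\widehat f}$ to the first factor. For $f=0$, any lift $X'\times X'^\vee$ is even, so $q'_{\widehat 0}(z,z')=\pair{z,z'}$.

We claim that
\begin{equation}\label{eq-claim}
q'_f=q'_h\circ g\quad\text{whenever $f=g^*h$ for some $g:X\to Z$ and an even isomorphism $h:Z\to Z^\vee$.}
\end{equation}
Indeed, a direct computation shows that
\[
(x,x',z)\mapsto(x,\ x'-g^\vee hz,\ z+gx)
\]
is an isomorphism from $(\widehat X,\widehat f)\perp(Z,h)$ to $(\widehat X,\widehat 0)\perp(Z,h)$. It sends $(x,0,0)$ to $(x,0,gx)$, which gives \eqref{eq-claim}. In particular, the two definitions of $q'_f$ agree for isomorphisms.

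Assertion (1) follows from \eqref{eq-claim}. The map $g^*f$ is a pullback of $\widehat f$. A sum $f_1+f_2$ is a pullback of $\widehat{f_1}\perp\widehat{f_2}$. The map $g+g^t$ is the pullback of $\widehat 0$ along $(1,g)$.

It remains to prove (2). If $f$ has an even lift $f'$, then $\widehat{f'}$ lifts $\widehat f$. So $q'_f=q_{f'}$, and this form vanishes on $\CF'$. Conversely, suppose that $q'_f$ vanishes on $\CF'$. By (1) we have $q'_{\widehat f}(z,z')=q'_f(z)+\pair{z,z'}$. This vanishes on $\CF'\oplus\CF'^\perp$, which is the Hodge filtration of $X'\times X'^\vee$. So $\widehat f$ has an even lift to this product. Its pullback to $X'$ is an even lift of $f$.
\end{proof}

With Lemma \ref{lem-basic} (3) and the Serre--Tate theorem, this completes the proof of Theorem \ref{intro-GM}.

\section{Construction of the local models}\label{sec-loc}

We return to the notations of the introduction. Over $\BZ_2$-algebras we do not distinguish $\CO_B$, $\CB$ and $\CQ$ from their $2$-adic completions.

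\subsection{Rigid lattices}
\begin{defn}\label{defn-rigid}
A \emph{module of type $\Lambda$} over a $\BZ_2$-algebra $R$ is a finite locally free $R$-module $H$ with an action of $\CO_B$, bilinear forms $\beta_H$ for $\beta\in\CB$, and quadratic forms $q_H$ for $q\in\CQ$. We require that $\beta\mapsto\beta_H$ and $q\mapsto q_H$ be linear, and that they commute with the operations
\[
\beta(x,y)\mapsto\beta(y,x),\quad \beta(x,y)\mapsto\beta(ax,by),\quad q(x)\mapsto q(ax),\quad q\mapsto\beta_q,\quad \beta\mapsto\beta(x,x)
\]
for $a,b\in\CO_B$. A \emph{similitude} is an $\CO_B$-linear isomorphism that multiplies all forms by a common unit. Let $\Sim(\Lambda,H)$ be the affine $R$-scheme of similitudes from $\Lambda\otimes R$ to $H$. We call $\Lambda$ \emph{rigid} if $\Sim(\Lambda,H)$ is smooth over $R$ for all $R$ and $H$.
\end{defn}

The common unit is determined by the similitude, since some element of $\CB$ takes the value $1$. Suppose that $\Lambda$ is rigid. Then $\sH=\Sim(\Lambda,\Lambda)$ is a smooth model of $G'$. The image of $\Sim(\Lambda,H)$ in $\Spec R$ is open, and $\Sim(\Lambda,H)$ is an $\sH$-torsor over this image. If moreover $\Lambda_W$ has stabilizer $\breve K$ in $G(\breve\BQ)$, then the closure of $G$ in $\sH$ is open and closed, and it equals $\sG$ by \cite[1.7.6]{BT84}.

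The $W$-span of $\breve K$ in $\End(V\otimes\breve\BQ)$ is stable under Frobenius. So it is $\fA\otimes W$ for a finite flat $\BZ_2$-algebra $\fA$. A lattice is $\sG$-stable if and only if it is an $\fA$-module. The following theorem is proved in Appendix \ref{app}.

\begin{thm}\label{thm-rigid}
If the $\fA$-module $\Lambda$ has $\fA$ as a direct summand, then $\Lambda$ is rigid.
\end{thm}

There is an equivariant embedding of the extended building of $G$ into that of $\GL(V)$ \cite{La}. The image of $\mathbf x$ is a graded lattice chain. Let $\Lambda_1$ be the direct sum of the lattices in one period. Its stabilizer in $G(\breve\BQ)$ is $\breve K$. The algebra $\fA[1/2]$ is semisimple and acts faithfully on $V_{\BQ_2}$. So, for any $\fA$-lattice $\Lambda_2$, we can choose
\begin{equation}\label{eq-choice}
\Lambda\subset V^r_{\BQ_2}\quad\text{with $\fA\oplus\Lambda_1\oplus\Lambda_2$ as a direct summand.}
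\end{equation}
This lattice is rigid, and its stabilizer is $\breve K$.

\subsection{Local models}
Let $\Lambda$ be any rigid lattice with stabilizer $\breve K$. The scheme $\RM^\naive$ is closed in the Grassmannian $\Gr(\Lambda)_{\CO_E}$. Its generic fiber is smooth and homogeneous under $G'$, and one of its components is the flag variety of $(G,\mathsf X)$. Since $\sH$ is smooth, it acts on $\RM^\rfl$ and on $\RM^\loc$.

We recall some properties of $\BM$ from \cite[\S21.4]{SW20}, \cite{AGLR} and \cite{GL}. It is a flat projective normal model of the flag variety with reduced special fiber. It has an action of $\sG^\circ$, and it is functorial. The set $\BM(k)$ is a finite union of Iwahori orbits in $G(\breve\BQ)/\sG^\circ(W)$, contained in one fiber of the Kottwitz map.

By functoriality there is a morphism $\BM\to\Gr(\Lambda)_{\CO_E}$. On $k$-points it is $g\mapsto g\Lambda_W/2\Lambda_W$. This is injective, because $\sG^\circ(W)$ is the kernel of the Kottwitz map on $\breve K$. So the morphism is finite, and $\BM$ is the normalization of its image. Thus $\BM$ is a connected component of $\RM^\loc$, and $\BM=\RM^\loc$ if $G=G'$.

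\subsection{The case of types A and C}
\begin{prop}\label{prop-closed}
Suppose that there is no factor of type D. Then there is an $\fA$-lattice $\Lambda_2$ such that $\BM\to\Gr(\Lambda)_{\CO_E}$ is a closed immersion for every $\Lambda$ as in \eqref{eq-choice}.
\end{prop}
\begin{proof}
The group $G_{\mathrm{der}}\otimes\breve\BQ$ is a product of groups $\mathrm{Res}_{F_0/\breve\BQ}G_1$. Here $G_1$ is $\mathrm{SL}_n$, $\mathrm{Sp}_n$, or the quasi-split group $\mathrm{SU}_n$ of a ramified quadratic extension $F/F_0$. We set $F=F_0$ in the first two cases. The standard representation $F^n$ is a $G$-stable summand of $V\otimes\breve\BQ$. We write the proof for one factor. In general one takes the product of all the constructions below.

\emph{Step 1: lattices and root groups.} Let $u\in F$ and $t\in F_0$ be uniformizers, and normalize $\val(u)=1$. In the first two cases we take $u=t$ and $\zeta=1$. In the unitary case we take $t=u\bar u$, so that $u^2-btu+t=0$ for some $b\in\CO_{F_0}$. We then set
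\[
\zeta=\bar u/u=b\bar u-1,\qquad \theta=u-\bar u=(1-\zeta)u .
\]
Choose a standard basis $(v_i)$ of $F^n$ whose apartment contains $\mathbf x$. By \cite{BT87}, the points of the apartment correspond to norms $\sum x_iv_i\mapsto\min(\val(x_i)+a_i)$, taken up to a constant.

In the unitary case we index the basis by $\pm1,\dots,\pm m$, and also by $0$ if $n$ is odd. Let $s_i$ be the sign of $i$. We scale the basis so that the hermitian form takes the value $1$ on $(v_0,v_0)$ and the value $s_i/\theta$ on $(v_i,v_{-i})$. The norms are then those with $a_0=0$ and $a_i+a_{-i}=-1$; see also \cite[\S2.2]{Y1}. The root groups consist of the maps
\begin{align}
v_j&\mapsto v_j+yv_i, & v_{-i}&\mapsto v_{-i}-s_is_j\bar yv_{-j},\label{eq-root1}\\
v_0&\mapsto v_0-s_i\theta\bar yv_i, & v_{-i}&\mapsto v_{-i}+yv_0+(z-s_iy\bar yu)v_i.\label{eq-root2}
\end{align}
Here $y\in F$, $z\in F_0$, $i,j\neq0$ and $i\neq\pm j$. If $n$ is even, then $y=0$ in \eqref{eq-root2}. The map \eqref{eq-root1} fixes the norm if and only if $\val(y)\geq a_j-a_i$. The map \eqref{eq-root2} fixes it if and only if $\val(y)\geq a_{-i}$ and $\val(z)\geq 2a_{-i}+1$. These conditions do not involve $\theta$.

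Let $L_\bullet$ be the lattice chain of $\mathbf x$. Each $L_j$ is $\breve K$-stable and has a basis of the form $(u^{r_i}v_i)$. The $L_j$ are defined over a finite unramified extension of $\BZ_2$. By restriction of scalars we find an $\fA$-lattice $\Lambda_2$ such that $\Lambda_2\otimes W$ has the sum of one period of $L_\bullet$ as a direct summand. Since $\BM$ is proper, it suffices to show that
\begin{equation}\label{eq-map}
\BM_k\to\prod\nolimits_j\Gr(L_j/2L_j),\qquad g\mapsto(gL_j/2L_j)_j
\end{equation}
is a closed immersion.

Fix an alcove whose closure contains $\mathbf x$. For a positive affine root $\gamma$ and $c\in W$, let $x_\gamma(c)$ be the corresponding root element. It has one nonzero parameter, of the form $y=cu^r$ or $z=ct^r$. This defines a morphism $x_\gamma:\BA^1_W\to\sG^\circ_W$. By the formulas above, the matrix of $x_\gamma(c)$ on each $L_j$ has entries in $\BZ[c,u,\zeta^{\pm1}]$, given by polynomials that do not depend on the field $F$. The same is clear for $\mathrm{SL}_n$ and $\mathrm{Sp}_n$.

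\emph{Step 2: a group in equal characteristic.} Write $\CO_{F_0}/2=k[t]/t^e$, and set $F_0'=k((t))$. In the unitary case, choose a nonzero lift $b'\in k[t]$ of $b$ modulo $2$. Let $F'/F'_0$ be the separable extension defined by $u^2-b'tu+t=0$. In the other cases let $F'=F_0'$. Then $\CO_F/2\simeq\CO_{F'}/t^e$, compatibly with $u$ and $\zeta$.

Define $G_1'$, $L'_\bullet$ and $x'_\gamma$ by the same formulas as before. The apartments and the affine roots of $G_1$ and $G_1'$ are identified. We have $L_\bullet/2=L'_\bullet/t^e$, and by Step 1 the elements $x_\gamma(c)$ and $x'_\gamma(c)$ act on it in the same way. Let $Z$ be the closed subscheme of the target of \eqref{eq-map} that classifies periodic chains of $\CO_F$-submodules. Taking preimages in $L'_\bullet$ embeds $Z$ in an affine flag variety of $\GL_n$ over $F'$.

Consider the lattice chain of any point of the apartment, and the closure of $G_1'$ in its automorphism group scheme over $k[[t]]$. The closure of each root group is an affine space, because $y$ and $z$ can be read off from the matrix entries. The closure of the diagonal torus is a product of copies of $\BG_m$ and $\mathrm{Res}_{\CO_{F'}/\CO_{F'_0}}\BG_m$. So the closure of $G_1'$ is smooth, by \cite[2.2.3--2.2.5]{BT84}. Since $G_1'$ is simply connected, it is the parahoric group scheme of the point. Therefore the corresponding affine flag variety of $G_1'$ is closed in that of $\GL_n$.

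\emph{Step 3: comparison of the cells.} The set $\BM(k)$ lies in a single orbit of $G_1(F_0)$. This is the orbit of an element $\nu$ that normalizes the maximal torus and the alcove. The stabilizer of $\nu L_\bullet$ in $G_1(F_0)$ is the parahoric subgroup of $\nu\mathbf x$. So \eqref{eq-map} is injective on $k$-points.

Each Iwahori orbit in $\BM(k)$ is that of a point $w\nu$. Here $w$ lies in the affine Weyl group, and we take it of minimal length modulo the stabilizer of $\nu\mathbf x$. Let $\gamma_1,\dots,\gamma_\ell$ be the positive affine roots made negative by $w^{-1}$, in the order given by a reduced word. The morphism
\[
\phi_w:\BA^\ell_k\to\BM_k,\qquad (c_i)\mapsto x_{\gamma_1}(c_1)\cdots x_{\gamma_\ell}(c_\ell)\,w\nu
\]
is a bijection onto the orbit. The same formula for $G_1'$ defines an isomorphism from $\BA^\ell_k$ onto a Schubert cell $C_w$ in the affine flag variety of $\nu\mathbf x$, see \cite[\S8]{PR08}. The chain $w\nu L_\bullet$ is split by the basis $(v_i)$. So, by Step 2, the composite of $\phi_w$ with \eqref{eq-map} is this isomorphism.

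Let $\Sigma\subset Z$ be the reduced image of $\BM_k$. It is closed, and it is the union of the cells $C_w$. So it is a union of Schubert varieties of $G_1'$. The map $\BM_k\to\Sigma$ is finite and bijective. It has a section over each cell, so it induces isomorphisms on all residue fields.

\emph{Step 4.} The Schubert varieties of the simply connected group $G_1'$ are normal \cite[Theorem 1.1]{Lo}. They are Frobenius split compatibly with their Schubert subvarieties \cite{CL}. Both results include odd unitary groups in characteristic two. So $\Sigma$ is Frobenius split, and hence weakly normal \cite[Proposition 1.2.5]{BK}. Since $\BM_k$ is reduced, $\BM_k\to\Sigma$ is an isomorphism.
\end{proof}

This proves the existence of $\Lambda$ in Theorem \ref{thm-main}, together with assertion (3).

\begin{remark}
The argument does not apply to type D, since almost all Schubert varieties of $\mathrm{SO}_{2n}$ in characteristic two are not normal \cite{HLR}. For this reason we keep \textbf{M5} as a datum in general.
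\end{remark}

\section{Construction of the moduli spaces}\label{sec-mod}

In \S\ref{sec-mod} and \S\ref{sec-comp}, $\Lambda$ is any rigid lattice with stabilizer $\breve K$.

\subsection{Representability}\label{subsec-rep}
Let $\CA^\flat$ be the functor defined by \textbf{M1}--\textbf{M3}. As in \cite[\S5]{Ko} and \cite[Chapter 6]{RZ}, condition \textbf{M1} defines a scheme that is finite over a moduli scheme of polarized abelian schemes with level structure. Condition \textbf{M2} is closed, and so is \textbf{M3} by Lemma \ref{lem-basic}. So $\CA^\flat$ is finite over that Siegel moduli scheme.

For a point of $\CA^\flat$ and $H=H(A)$, we set
\[
\beta_H(z,z')=\Phi(z,\lambda_\beta z'),\qquad q_H=q_f\quad\text{with }f=\lambda_{\beta_q}.
\]
Since $\lambda^t=-\lambda$ and $\lambda$ induces $*$, the transpose of $\beta$ corresponds to $\lambda_\beta^t$. The form $\beta(a-,b-)$ corresponds to $\iota(a)^\vee\lambda_\beta\iota(b)$. So Proposition \ref{prop-q} shows that $H$ is a module of type $\Lambda$.

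As $\Lambda$ is rigid, \textbf{M4} defines an open subscheme $\CA^\naive\subset\CA^\flat$. Over it we have the $\sH$-torsor $\wt\CA^\naive=\Sim(\Lambda,H)$. Condition \textbf{M4} is automatic in characteristic zero. Indeed, there $H$ is isomorphic to $V\otimes\kappa$ as a $B$-module, and a perfect skew-hermitian form on a $B\otimes\kappa$-module is unique up to isomorphism.

The Hodge filtration defines an $\sH$-equivariant morphism
\[
\pi:\wt\CA^\naive\to\RM^\naive,\qquad (A,\iota,\lambda,\eta,g)\mapsto g^{-1}(\CF).
\]
The finite equivariant scheme $\wt\CA=\wt\CA^\naive\times_{\RM^\naive}\RM^\loc$ over $\wt\CA^\naive$ descends to a finite scheme over $\CA^\naive$. This scheme represents $\CA$.

\subsection{The local model diagram}
\begin{prop}\label{prop-diagram}
The morphism $\pi$ is smooth of relative dimension $\dim G$.
\end{prop}
\begin{proof}
Over $E$, conditions \textbf{M2} and \textbf{M3} are open and closed, and a quadratic form is determined by its polar form. So there the assertion is the classical one.

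It remains to check the lifting criterion for a small extension $R'\to R$ of artinian $\CO_{\breve E}$-algebras. Let $(A,\iota,\lambda,\eta,g)$ be a point over $R$. Let $\CF_0'\in\RM^\naive(R')$ lift its image under $\pi$. By Theorem \ref{thm-GM} (1), the module $H'=\BD(A[2^\infty])(R')$ is a module of type $\Lambda$ that lifts $H(A)$. Since $\Lambda$ is rigid, $g$ lifts to a similitude $g':\Lambda\otimes R'\to H'$.

By the theorems of Serre--Tate and Grothendieck--Messing, the filtration $\CF'=g'(\CF_0')$ defines a lift $A'$ of $A$. The action $\iota$ lifts because $\CF'$ is $\CO_B$-stable, and it satisfies the Kottwitz condition. The maps $\lambda_\beta$ lift because all $\beta_{H'}$ vanish on $\CF'$. The lifts of the $\lambda_{\beta_q}$ are even because all $q_{H'}$ vanish on $\CF'$, by Theorem \ref{thm-GM} (2). The level structure lifts uniquely. By Theorem \ref{thm-GM} (2) and Lemma \ref{lem-pairings}, we have $H(A')=H'$ as modules of type $\Lambda$. So we have found a lift over $\CF_0'$.

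The argument shows that the lifts over $\CF_0'$ correspond bijectively to the lifts $g'$ of $g$. So the relative dimension is that of $\sH$.
\end{proof}

By base change, $\wt\CA\to\RM^\loc$ is smooth as well. This proves Theorem \ref{thm-main} (1).

\subsection{Rapoport--Zink spaces}
Let $\mathbb X$ be a $2$-divisible group over $k$ of height $\dim V$. Suppose that it has an action of $B\otimes\BQ_2$ up to isogeny and a quasi-polarization inducing $*$. Let $S$ be an $\CO_{\breve E}$-scheme on which $2$ is locally nilpotent. Consider $2$-divisible groups $X$ over $S$ with a quasi-isogeny from $\mathbb X$ modulo $2$. By rigidity of quasi-isogenies, $X$ inherits a rational action $\iota$ and a quasi-polarization.

Let $\CN(S)$ be the set of such objects for which the analogues of \textbf{M1}--\textbf{M4} hold, without level structure, together with a lift as in \textbf{M5}. Here $\lambda$ is locally the inherited quasi-polarization multiplied by a power of $2$.

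\begin{thm}\label{thm-RZ}
The functor $\CN$ is representable by a formal scheme that is locally formally of finite type over $\CO_{\breve E}$. Its $\sH$-torsor maps to $\RM^\loc$, and this map is formally smooth on the complete local rings at all $k$-points. In particular, $\CN$ is flat and normal.
\end{thm}
\begin{proof}
We start from the formal scheme of \cite[Theorem 2.16]{RZ}. Conditions \textbf{M1}--\textbf{M3} are closed, by \cite[Proposition 2.9]{RZ} and Lemma \ref{lem-basic} (2). As in \S\ref{subsec-rep}, condition \textbf{M4} is open and \textbf{M5} is represented by a finite morphism. The proof of Proposition \ref{prop-diagram} applies without the appeal to Serre--Tate.
\end{proof}

\section{Comparison with the canonical integral models}\label{sec-comp}

\begin{prop}\label{prop-type}
Let $L/\breve E$ be finite, and let $(A,\iota,\lambda,\eta)\in\CA^\flat(\CO_L)$. Suppose that the Tate module $T$ of $A_L$ is similar to $\Lambda$. Then $H(A)$ is similar to $\Lambda\otimes\CO_L$.
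\end{prop}
\begin{proof}
We follow \cite[Lemma 3.3.5]{KP}. We may enlarge $L$, since a similitude over $k$ lifts to $\CO_L$ by rigidity. Identify $T$ with $\Lambda$. The Galois group acts through $\sH(\BZ_2)$, and we may assume that it acts through the open subgroup $\sG^\circ(\BZ_2)$. Every representation of $\sG^\circ$ then gives a crystalline lattice. Applying $\fM$, we get a tensor functor to vector bundles on the punctured spectrum of $\fS$.

This functor is exact after inverting $2$, because $G$ is reductive. It is exact at the prime $(2)$ by \S\ref{subsec-BK}. So it defines a $\sG^\circ$-torsor. By \cite[Corollary 1.2]{An}, every torsor under a parahoric group scheme on the punctured spectrum of $\fS$ extends to $\fS$. So it is trivial.

We obtain an $\CO_B$-linear isomorphism $\Lambda\otimes\fS\simeq\fM(T)$ that respects all $\beta\in\CB$ up to a common unit. Pull it back along $\varphi$ and reduce modulo $\mathcal E$. By \S\ref{subsec-BK} and Lemma \ref{lem-pairings}, we get an isomorphism $\Lambda\otimes\CO_L\simeq H(A)$ with the same properties. It also respects the quadratic forms, because $\CO_L$ has no $2$-torsion.
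\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} (2)]
The Tate module at a point of $\Sh_K$ is similar to $\Lambda$. So \textbf{M2} and \textbf{M3} hold there, by Lemma \ref{lem-basic} (3). By the complex uniformization, as in \cite[\S8]{Ko}, the map $\Sh_K\to\CA^\flat_E$ is an open and closed immersion. For type D, we use here that an element of $G'(\BQ)$ that lies in $G(\BA_f^p)$ belongs to $G(\BQ)$.

By \cite[Theorem 4.5.2]{PR24} and \cite[\S4]{DHKZ}, the canonical model $\sS_K$ is the normalization in $\Sh_K$ of the Siegel moduli scheme attached to any lattice with stabilizer $\breve K$. (One passes to a self-dual lattice by the finite map given by Zarhin's trick.) Since $\CA^\flat$ is finite over the Siegel moduli scheme, we get a finite morphism $\sS_K\to\CA^\flat$.

By flatness, every $k$-point of $\sS_K$ lifts to some $\CO_L$. So Proposition \ref{prop-type} shows that this morphism factors through the open subscheme $\CA^\naive$. Since $\sS_K$ is flat and normal, it lifts to a finite morphism $\sS_K\to\CA$. On generic fibers this is an open and closed immersion. As $\CA$ is flat and normal, it is an open and closed immersion.
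\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-diagram}]
Let $\wt\sS_K$ be the open and closed subscheme of $\wt\CA$ that lies over $\sS_K\subset\CA$ and over $\BM\subset\RM^\loc$. It is smooth over both. If $G=G'$, it is the required torsor.

In general, the stabilizer in $G'$ of the component $\BM_E$ is $G$. So $\wt\sS_K$ is a $\sG$-torsor over its image in $\sS_K$, and this image contains the generic fiber. The similitude in Proposition \ref{prop-type} comes from a trivialization of the fiber functor on representations of $G$. For a point of $\Sh_K$, the de Rham comparison respects the Hodge tensors that define $G$ \cite{Bl}. So this similitude carries the Hodge filtration into $\BM_E$. Hence the image contains every $k$-point of $\sS_K$.

The local model $\BM$ has reduced special fiber \cite{GL} and is Cohen--Macaulay \cite{HSY}. The canonical model of level $\sG^\circ(\BZ_2)K^p$ is finite \'etale over $\sS_K$ \cite{DHKZ}. The remaining assertions follow.
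\end{proof}

\begin{example}
Smaller lattices than \eqref{eq-choice} are often rigid. Let $F$ be an imaginary quadratic field in which $2$ ramifies, and let $G=\mathrm{GU}(n-1,1)$ with $n=2m+1\geq3$. Take for $\Lambda$ the lattice $\Lambda_m$ of \cite{Y1}. Then $\CO_B=\CO_F\otimes\BZ_{(2)}$, the module $\CQ$ is generated by the hermitian norm $q$, and $\CB$ is generated by $\beta_q$ over $\CO_B$. By \cite[Appendix A]{Y1}, the lattice is rigid. By \cite[Theorem 1.2]{Y1}, the scheme $\RM^\rfl$ is smooth.

So $\sS_K$ is a union of components of a smooth moduli space of abelian schemes $A$ of dimension $n$ with an action of $\CO_F$. Conditions \textbf{M2} and \textbf{M3} say that the single map $f=\lambda_{\beta_q}:A\to A^\vee$ is an even homomorphism. The pair $(H(A),q_f)$ is a hermitian quadratic module. Its Hodge filtration satisfies the hyperbolicity condition of \cite{Y1}, by Proposition \ref{prop-q}.
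\end{example}

\appendix
\section{Normal forms of modules of type $\Lambda$}\label{app}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
Since $\breve K$ is Zariski dense in $G$, we have $\CO_B=\End_\fA(\Lambda)$. Let $\epsilon\in\CO_B$ be the projector onto the summand $\fA$, and let $v_0\in\Lambda$ be the element $1$ of this summand. For $v\in\Lambda$, let $b_v\in\CO_B$ be the projection to $\fA$ followed by $a\mapsto av$. Then
\[
b_vv_0=v,\qquad b_{v_0}=\epsilon,\qquad b_v\epsilon=b_v,\qquad bb_v=b_{bv}\quad(b\in\CO_B).
\]
Let $H$ be a module of type $\Lambda$ over $R$. These identities show that the $\CO_B$-linear maps $\Lambda\otimes R\to H$ are exactly the maps $g_z:v\mapsto b_vz$, for $z\in\epsilon H$.

Let $\CQ_0=\{q\in\CQ\mid q=q\circ\epsilon\}$. We claim that $g_z$ multiplies all forms by $c$ if and only if
\begin{equation}\label{eq-A}
q_H(z)=c\,q(v_0)\quad\text{for all }q\in\CQ_0 .
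\end{equation}
The condition is clearly necessary. Conversely, let $\beta\in\CB$ and $v,w\in\Lambda$. The form $x\mapsto\beta(b_vx,b_wx)$ lies in $\CQ_0$. For this form, \eqref{eq-A} reads $\beta_H(g_zv,g_zw)=c\beta(v,w)$. For $q\in\CQ$, the form $q\circ b_v$ lies in $\CQ_0$, and it gives $q_H(g_zv)=cq(v)$. The polar forms are already matched, so the claim follows.

Thus $\Sim(\Lambda,H)$ is open in the closed subscheme of $\epsilon H\times\BG_m$ defined by \eqref{eq-A}, where $q$ runs through a basis of $\CQ_0$. We apply the Jacobian criterion at a geometric point. Using the similitude given by this point, we may assume that $H=\Lambda\otimes\kappa$, $z=v_0$ and $c=1$. The differential of the equation for $q$ is
\[
(\dot z,\dot c)\mapsto\beta_q(1,\dot z)-\dot c\,q(1),\qquad \dot z\in\fA\otimes\kappa .
\]
So it suffices to show that the map of free $\BZ_2$-modules
\[
\CQ_0\to\fA^\vee\oplus\BZ_2,\qquad q\mapsto(\beta_q(1,-),\,q(1))
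\]
is injective modulo $2$.

Suppose that $\beta_q(1,-)$ and $q(1)$ are divisible by $2$. Let $\chi$ be the similitude character of $G$. For $g,g'\in\breve K$ we have
\[
q(g)=\chi(g)q(1)\in2W,\qquad \beta_q(g,g')=\chi(g)\beta_q(1,g^{-1}g')\in2W .
\]
Since $\breve K$ spans $\fA\otimes W$, all values of $q$ are divisible by $2$. Hence $q/2\in\CQ_0$, as required.
\end{proof}

\begin{thebibliography}{DHKZ}

\bibitem[An]{An} J. Ansch\"utz, \emph{Extending torsors on the punctured $\Spec(A_{\inf})$}, J. reine angew. Math. 783 (2022); arXiv:1804.06356.

\bibitem[AGLR]{AGLR} J. Ansch\"utz, I. Gleason, J. Louren\c co, T. Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[BBM]{BBM} P. Berthelot, L. Breen, W. Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, 1982.

\bibitem[BO]{BO} P. Berthelot, A. Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

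\bibitem[BE]{BE} D. Bertrand, B. Edixhoven, \emph{Pink's conjecture on unlikely intersections and families of semi-abelian varieties}, arXiv:1904.01788.

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

\bibitem[Bl]{Bl} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in: Motives, Proc. Sympos. Pure Math. 55, Part 2, 1994.

\bibitem[Br]{Br} L. Breen, \emph{Biextensions altern\'ees}, Compositio Math. 63 (1987).

\bibitem[BK]{BK} M. Brion, S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, 2005.

\bibitem[BT84]{BT84} F. Bruhat, J. Tits, \emph{Groupes r\'eductifs sur un corps local II}, Publ. Math. IH\'ES 60 (1984).

\bibitem[BT87]{BT87} F. Bruhat, J. Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local I, II}, Bull. Soc. Math. France 112 (1984) and 115 (1987).

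\bibitem[CL]{CL} R. Cass, J. Louren\c co, \emph{Mod $p$ sheaves on Witt flags}, arXiv:2503.01796.

\bibitem[Cho]{Cho} S. Cho, \emph{A uniform construction of smooth integral models and a recipe for computing local densities}, arXiv:1412.6218.

\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{On a conjecture of Pappas and Rapoport}, arXiv:2403.19771.

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[GY]{GY} W. T. Gan, J.-K. Yu, \emph{Group schemes and local densities}, Duke Math. J. 105 (2000).

\bibitem[GL]{GL} I. Gleason, J. Louren\c co, \emph{Tubular neighborhoods of local models}, Duke Math. J. 173 (2024).

\bibitem[G\"o]{Go} U. G\"ortz, \emph{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. 321 (2001).

\bibitem[HLR]{HLR} T. Haines, J. Louren\c co, T. Richarz, \emph{On the normality of Schubert varieties: remaining cases in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

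\bibitem[HSY]{HSY} X. He, F. Schremmer, Q. Yu, \emph{Cohen--Macaulayness of local models via shellability of the admissible set}, arXiv:2603.05875.

\bibitem[KM]{KM} W. Kim, K. Madapusi Pera, \emph{$2$-adic integral canonical models}, Forum Math. Sigma 4 (2016).

\bibitem[Ki]{Ki} D. Kirch, \emph{Construction of a Rapoport--Zink space for $\mathrm{GU}(1,1)$ in the ramified $2$-adic case}, arXiv:1506.05390.

\bibitem[KP]{KP} M. Kisin, G. Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).

\bibitem[KPZ]{KPZ} M. Kisin, G. Pappas, R. Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, preprint, 2024.

\bibitem[Ko]{Ko} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[La]{La} E. Landvogt, \emph{Some functorial properties of the Bruhat--Tits building}, J. reine angew. Math. 518 (2000).

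\bibitem[Lo]{Lo} J. Louren\c co, \emph{Distributions and normality theorems}, arXiv:2312.17121.

\bibitem[MM]{MM} B. Mazur, W. Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, 1974.

\bibitem[Me]{Me} W. Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264, 1972.

\bibitem[Oo]{Oo} F. Oort, \emph{Finite group schemes, local moduli for abelian varieties, and lifting problems}, Compositio Math. 23 (1971).

\bibitem[PR08]{PR08} G. Pappas, M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008).

\bibitem[PR24]{PR24} G. Pappas, M. Rapoport, \emph{$p$-adic shtukas and the theory of global and local Shimura varieties}, Camb. J. Math. 12 (2024).

\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{On Shimura varieties for unitary groups}, Pure Appl. Math. Q. 17 (2021).

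\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.

\bibitem[SW13]{SW13} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).

\bibitem[SW20]{SW20} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, 2020.

\bibitem[Va]{Va} A. Vasiu, \emph{Integral models in unramified mixed characteristic $(0,2)$ of hermitian orthogonal Shimura varieties of PEL type, Parts I and II}, arXiv:math/0307205 and math/0606698.

\bibitem[Y1]{Y1} J. Yang, \emph{Wildly ramified unitary local models for special parahorics. The odd dimensional case}, arXiv:2406.16774.

\bibitem[Y2]{Y2} J. Yang, \emph{$2$-adic integral models of some Shimura varieties with parahoric level structure}, arXiv:2301.12981.

\end{thebibliography}
\end{document}
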